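# Majorizing measures and convex order from the entropy cost of translations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pathak and Zhivotovskiy proved the lower bound of the majorizing measures theorem for random vectors $X$ whose translates satisfy a quadratic Kullback–Leibler bound. We replace the quadratic bound by an arbitrary convex doubling cost $c$. We show that an explicit multiple of $X$ dominates, in convex order, every centered vector whose log-Laplace transform is at most $c^*$. In particular, every 1-subgaussian vector is dominated by $e=2.718\ldots$ times a standard Gaussian vector. Under a type condition on $c$ we obtain the full generic chaining lower bound. This gives a two-sided majorizing measures theorem, and Latała's Sudakov minoration conjecture, for a broad class of log-concave Gibbs measures and for all central sections of $\ell_q$ balls with $1<q<3$.

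## 1. Introduction

For a centered (integrable, mean zero) random vector $X$ in $\mathbb R^n$ and a nonempty bounded set $T\subset\mathbb R^n$, put
$$w_X(T)=\mathbb E\sup_{t\in T}\langle X,t\rangle,\qquad K_X(h)=\mathrm{KL}\big(\mathcal L(X+h)\,\|\,\mathcal L(X)\big),\qquad \Lambda_X(t)=\log\mathbb Ee^{\langle t,X\rangle}.$$
We write $Y\le_{cx}X$ if $\mathbb Ef(Y)\le\mathbb Ef(X)$ for all convex $f:\mathbb R^n\to\mathbb R$. The Euclidean norm is $|\cdot|$, the Legendre transform of $c$ is $c^*$, and $G$ is a standard Gaussian vector. A vector $Y$ is *1-subgaussian* if $\Lambda_Y(t)\le|t|^2/2$.

For a family of norms indexed by $p\ge1$, the chaining functional is
$$\gamma(T)=\inf\,\sup_{t\in T}\sum_{k\ge0}\Delta_k(A_k(t)).$$
Here $\Delta_k$ is the diameter in the norm of index $2^k$. The infimum is over *admissible sequences*, that is, increasing partitions $(\mathcal A_k)$ of $T$ with $|\mathcal A_0|=1$ and $|\mathcal A_k|\le2^{2^k}$, and $A_k(t)$ is the cell containing $t$. The norms $\sqrt p\,|t|$ give Talagrand's $\gamma_2(T)$. The norms $\|\langle X,t\rangle\|_{L^p}$ give a functional $\gamma_X(T)$, and $w_X(T)\le C\gamma_X(T)$ always holds with a universal $C$ (see [LT]).

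### 1.1 Previous results

Building on Liu [Li] and Zadik [Za], Pathak and Zhivotovskiy [PZ] extended Talagrand's theorem [T1] as follows:
$$K_X(h)\le\kappa|h|^2\ \text{ for all }h\quad\Longrightarrow\quad w_X(T)\gtrsim\kappa^{-1/2}\gamma_2(T).\tag{1}$$
This says nothing when $K_X$ grows faster than quadratically, and it never detects more than Gaussian behaviour. For independent symmetric exponential coordinates and $T=\{e_1,\dots,e_n\}$ it gives $\sqrt{\log n}$, whereas the truth is $\log n$.

Sharp non-Gaussian bounds are known for *independent* coordinates. They are due to Talagrand [T2], Latała [La1], Latała and Tkocz [LT], and Bednorz and Latała [BeL]. The most recent are those of Liu and Zadik [LZ] and of Hu, Wang and Wu [HWW], who treat all independent symmetric coordinates with log-concave tails.

For dependent log-concave vectors, even the single-scale Sudakov minoration is a conjecture [La2, MMP]. It is known for rotationally invariant laws and $\ell_q$ balls [La2]. A recent preprint of Bednorz, Martynek and Meller [BMM] treats unconditional laws.

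Finally, van Handel [vH1] deduced from [Li] that $Y\le_{cx}CG$ for every 1-subgaussian $Y$. Song and Talagrand [ST] gave a short derivation from the majorizing measures theorem. The universal constant $C$ is left unspecified in these statements. In dimension one its best value is $\sqrt{\pi/2}$ [Zh].

### 1.2 New results

Let $1\le a\le b<\infty$. An *$(a,b)$-cost* is a convex function $c:\mathbb R^n\to[0,\infty)$, vanishing exactly at $0$, such that
$$s^ac(h)\le c(sh)\le s^bc(h)\qquad(s\ge1,\ h\in\mathbb R^n).$$
This is only a doubling condition. If $c(2h)\le Dc(h)$, then $f(s)=c(sh)$ satisfies $f(s)\le sf'_+(s)\le f(2s)-f(s)\le(D-1)f(s)$, so $(a,b)=(1,D-1)$ works.

**Theorem 1.** *Let $c$ be an $(a,b)$-cost, and let $X,Y$ be centered random vectors with $K_X\le c$ and $\Lambda_Y\le c^*$. Then*
$$Y\le_{cx}\frac{eb}{a}\,X.$$

No independence, symmetry or log-concavity is assumed, and the proof uses no chaining.

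**Corollary 2.** *Let $X$ be centered.*

*(i) If $K_X(h)\le\kappa|h|^2$, then $Y\le_{cx}e\sqrt{2\kappa}\,X$ for every 1-subgaussian $Y$. In particular $w_X(T)\ge w_G(T)/(e\sqrt{2\kappa})$, and $Y\le_{cx}eG$ in every dimension.*

*(ii) If $K_X(h)\le\sum_i\min(h_i^2,|h_i|)$, then $\mathcal E\le_{cx}8eX$, where $\mathcal E$ has independent coordinates with density $\frac12e^{-|x|}$.*

*Proof.* For (i), take $c=\kappa|\cdot|^2$ and apply Theorem 1 to $Y/\sqrt{2\kappa}$. For $X=G$ we have $\kappa=1/2$.

For (ii), take the $(1,2)$-cost $\sum_iH(h_i)$, where $H(x)=x^2$ on $[-1,1]$ and $H(x)=2|x|-1$ elsewhere. Then $H^*(s)=s^2/4$ for $|s|\le2$, and $H^*(s)=\infty$ otherwise. Since $-\log(1-s^2/16)\le s^2/4$ for $|s|\le2$, Theorem 1 applies to $Y=\mathcal E/4$. ∎

By Talagrand's theorem for $\mathcal E$ [T2], part (ii) gives
$$w_X(T)\gtrsim\gamma_2(T)+\gamma_1(T,\ell_\infty),$$
while (1) gives only the first term. Part (ii) applies to every centered density $e^{-V}$ with $V\in C^2$, $\nabla^2V\preceq I$ and $|\partial_iV|\le1$ for all $i$. To see this, split $h$ into its small and large coordinates in $K_X(h)=\mathbb E[V(X+h)-V(X)]$.

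For an even cost $c$ and $p>0$, put
$$B_p=\{c\le p\},\qquad \|t\|_{(p)}=\max_{h\in B_p}\langle t,h\rangle,$$
and let $\gamma_c$ be the chaining functional of these norms. With $\varepsilon_i$ independent random signs, say that $c$ satisfies $(\mathrm T_m)$ if
$$\mathbb E\Big\|\sum_{i=1}^m\varepsilon_it_i\Big\|_{(p)}\le\frac m{64}\max_i\|t_i\|_{(p)}\qquad\text{for all }p\ge1\text{ and }t_1,\dots,t_m\in\mathbb R^n.$$
This holds for some $m$ if the norms have a nontrivial Rademacher type uniformly in $p$. Lemma 9 verifies it for Orlicz-type costs.

**Theorem 3.** *Let $c$ be an even $(a,b)$-cost satisfying $(\mathrm T_m)$, and let $X$ be centered with $K_X\le c$. Then, with $C$ universal,*
$$\gamma_c(T)\le C\,b\,m\;w_X(T)\qquad\text{for every nonempty bounded }T.$$

The result (1) is exactly the case $c=\kappa|\cdot|^2$, for which $b=2$ and $m=64^2$.

Call $\phi:\mathbb R\to\mathbb R$ a *regular potential* if it is even and $C^1$, vanishes at $0$, is $C^2$ on $(0,\infty)$, and satisfies
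$$\phi''(x)\asymp x^\alpha\ \text{ on }(0,1],\qquad \phi''(x)\asymp x^\beta\ \text{ on }[1,\infty)$$
for some $|\alpha|<1$ and $\beta>-1$. Examples are $|x|^q$ for $1<q<3$, and $x^2+|x|^q$ and $(1+x^2)^{q/2}-1$ for all $q>1$.

**Theorem 4.** *Let $\Phi$ be a finite family of regular potentials. Let $X$ have density proportional to*
$$\exp\Big(-\sum_{j=1}^N\phi_j(\langle v_j,x\rangle)\Big),$$
*where $\phi_j\in\Phi$ and $v_1,\dots,v_N$ are arbitrary nonzero vectors spanning $\mathbb R^n$. The following hold with $C$ depending only on $\Phi$.*

1. *$C^{-1}\gamma_X(T)\le w_X(T)\le C\gamma_X(T)$ for every nonempty bounded $T$.*
2. *(Sudakov minoration.) If $p\ge1$, $|T|\ge e^p$, and $\|\langle X,t-s\rangle\|_{L^p}\ge\delta$ for all distinct $s,t\in T$, then $w_X(T)\ge\delta/C$.*
3. *Every centered $Y$ with $\Lambda_Y\le\Lambda_X$ satisfies $Y\le_{cx}CX$.*

One example is the lattice field with energy $\sum_{i\sim j}(x_i-x_j)^2+\sum_i(x_i^2+x_i^4)$ on any finite graph. The constants are then universal, whereas (1) does not apply. In general these measures have no symmetry other than $x\mapsto-x$.

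**Corollary 5.** *Let $1<q<3$, and let $U$ be uniform on the unit ball of any subspace of $\ell_q^N$. Then statements 1 and 2 of Theorem 4 hold for $U$, with $C$ depending only on $q$.*

To my knowledge, Theorem 1 is new for general costs, as are Theorems 3 and 4 and Corollary 5. In the quadratic case, Corollary 2(i) with an unspecified constant could be obtained from (1) by the tensorization arguments of [Li, vH1]. What is new there is the constant $e$ and the direct proof.

**Sources of ideas.** Fixing the law of the index goes back to Fernique, and its link with convex order is from [vH1]. Self-couplings with bounded information are from [Li], and the use of an additive channel is from [Za, PZ]. The main new step is that we do not transmit a multiple of the index through the channel. We transmit a *nonlinear* function of it, built scale by scale by a minimax argument.

The proof of Theorem 3 also uses Maurey's empirical method, in the spirit of [BPST], and a partition recursion in the spirit of [vH2]. The Prékopa–Leindler argument in Section 5 follows Bobkov and Ledoux [BoL].

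## 2. A potential on signals

Let $\pi$ be a probability measure with finite support $F\subset\mathbb R^n$. For an integrable vector $Z$, let
$$w_Z(\pi)=\max\mathbb E\langle Z,\theta\rangle$$
over all couplings of $Z$ with $\theta\sim\pi$. The maximum is attained, because the Markov kernels from $Z$ to $F$ with output law $\pi$ form a weak-$*$ compact subset of $L^\infty(\mathcal L(Z))^F$. Clearly $w_X(\pi)\le w_X(F)$.

For $u,r:F\to\mathbb R^n$, write $\langle u,r\rangle_\pi=\sum_t\pi(t)\langle u(t),r(t)\rangle$. Let $X$ be centered, and let $\theta\sim\pi$ be independent of $X$. For a *signal* $S:F\to\mathbb R^n$ define
$$\Psi_\pi(S)=w_{X+S(\theta)}(\pi)-\mathbb E\langle S(\theta),\theta\rangle.$$
Coupling $X+S(\theta)$ with $\theta$ itself shows that
$$\Psi_\pi\ge0,\qquad\text{and clearly}\qquad\Psi_\pi(0)=w_X(\pi).\tag{2}$$

**Lemma 6.** *For every signal $S$ there are probability measures $Q$ and $(P_t)_{t\in F}$ on $F$ such that*
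$$\sum_t\pi(t)P_t=\pi,\qquad \mathrm{KL}(P_t\|Q)\le K_X(S(t))\quad(t\in F),$$
*and such that $r(t)=t-\int s\,dP_t(s)$ satisfies*
$$\Psi_\pi(S')\ge\Psi_\pi(S)+\langle S-S',r\rangle_\pi\qquad\text{for every signal }S'.$$

*Proof.* Let $Z=X+S(\theta)$, and let $M(z,\cdot)$ be a Borel kernel attaining $w_Z(\pi)$. Given $(X,\theta)$, draw $\theta'$ from $M(Z,\cdot)$, so that $\theta'\sim\pi$. Put
$$P_t=\mathbb EM(X+S(t),\cdot)=\mathcal L(\theta'\mid\theta=t),\qquad Q=\mathbb EM(X,\cdot).$$
The bound on $\mathrm{KL}(P_t\|Q)$ is the data processing inequality. For any $S'$,
$$w_{X+S'(\theta)}(\pi)\ge\mathbb E\langle X+S'(\theta),\theta'\rangle=w_Z(\pi)-\mathbb E\langle(S-S')(\theta),\theta'\rangle.$$
Subtracting $\mathbb E\langle S'(\theta),\theta\rangle$ gives $\Psi_\pi(S')\ge\Psi_\pi(S)+\mathbb E\langle(S-S')(\theta),\theta-\theta'\rangle$, which is the claim. ∎

## 3. Proof of Theorem 1

For $p>0$, define two sets of functions $F\to\mathbb R^n$:
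$$\mathcal U_p=\{u:\ \mathbb Ec(u(\theta))\le p\},$$
$$\mathcal R_p=\big\{t\mapsto t-\mathbb E[\theta'\mid\theta=t]\ :\ \theta,\theta'\sim\pi,\ I(\theta;\theta')\le p\big\}.$$
Both are nonempty, compact and convex. For $\mathcal R_p$, note that $I(\theta;\theta')=\mathrm{KL}(\mathcal L(\theta,\theta')\|\pi\otimes\pi)$ is convex and continuous in the coupling.

The definition of a cost gives
$$\lambda^{1/b}\,\mathcal U_p\subset\mathcal U_{\lambda p}\subset\lambda^{1/a}\,\mathcal U_p\qquad(\lambda\ge1).\tag{3}$$
Hence, for $0<\epsilon<1$,
$$\mathcal U_{(1-\epsilon)^bp}+\epsilon\,\mathcal U_p\subset(1-\epsilon)\,\mathcal U_p+\epsilon\,\mathcal U_p=\mathcal U_p.\tag{4}$$
The inclusions (3) and (4) also hold for the sets $B_p$.

Using the minimax theorem, define
$$\delta(p)=\min_{r\in\mathcal R_p}\max_{u\in\mathcal U_p}\langle u,r\rangle_\pi=\max_{u\in\mathcal U_p}\min_{r\in\mathcal R_p}\langle u,r\rangle_\pi\ge0,\qquad J_c(\pi)=\int_0^\infty\delta(p)\,\frac{dp}p.$$
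By (3), $p^{-1/a}\delta(p)$ is nonincreasing, so $\delta$ is measurable.

**Proposition 7.** *Let $X,Y$ be centered. If $K_X\le c$, then $J_c(\pi)\le b\,w_X(\pi)$. If $\Lambda_Y\le c^*$, then $w_Y(\pi)\le\frac ea J_c(\pi)$.*

*Proof.* We use Frullani's identity: for a bounded monotone $f$ on $(0,\infty)$ and $\lambda>0$,
$$\int_0^\infty\big(f(\lambda p)-f(p)\big)\frac{dp}p=\big(f(\infty)-f(0+)\big)\log\lambda.\tag{5}$$

*First inequality.* Let $g(p)=\inf_{\mathcal U_p}\Psi_\pi$. This function is nonincreasing, and $0\le g\le w_X(\pi)$ by (2). Fix $p>0$ and $\epsilon\in(0,1)$. Choose $u\in\mathcal U_p$ with $\langle u,r\rangle_\pi\ge\delta(p)$ for all $r\in\mathcal R_p$.

Let $S'\in\mathcal U_{(1-\epsilon)^bp}$. By (4), $S=S'+\epsilon u$ belongs to $\mathcal U_p$. Apply Lemma 6 to $S$. The resulting self-coupling of $\pi$ has
$$I(\theta;\theta')\le\sum_t\pi(t)\,\mathrm{KL}(P_t\|Q)\le\mathbb Ec(S(\theta))\le p.$$
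Thus $r\in\mathcal R_p$, and
$$\Psi_\pi(S')\ge\Psi_\pi(S)+\epsilon\langle u,r\rangle_\pi\ge g(p)+\epsilon\,\delta(p).$$
Taking the infimum over $S'$ gives $\epsilon\,\delta(p)\le g((1-\epsilon)^bp)-g(p)$. By (5),
$$\epsilon J_c(\pi)\le b\log\frac1{1-\epsilon}\;w_X(\pi).$$
Divide by $\epsilon$ and let $\epsilon\to0$.

*Second inequality.* Let $W(p)$ be the supremum of $\mathbb E\langle Y,\theta\rangle$ over couplings with $\theta\sim\pi$ and $I(Y;\theta)\le p$. This function is nonnegative and nondecreasing. It equals $w_Y(\pi)$ for $p\ge\log|F|$.

Given any coupling, put $u(t)=\mathbb E[Y\mid\theta=t]$. Since $c=c^{**}\le\Lambda_Y^*$, the Donsker–Varadhan inequality gives
$$c(u(t))\le\sup_v\{\langle v,u(t)\rangle-\Lambda_Y(v)\}\le\mathrm{KL}\big(\mathcal L(Y\mid\theta=t)\,\|\,\mathcal L(Y)\big).$$
Averaging over $t$,
$$\mathbb Ec(u(\theta))\le I(Y;\theta).\tag{6}$$
By (3), the sets $\mathcal U_p$ shrink to $\{0\}$ as $p\to0$. Since $\mathbb E\langle Y,\theta\rangle=\mathbb E\langle u(\theta),\theta\rangle$, it follows that $W(0+)=0$.

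Now fix $\lambda>1$ and a coupling with $I(Y;\theta)\le\lambda p$. By (6) and (3), $u\in\lambda^{1/a}\mathcal U_p$. Let $(\theta,\theta')$ be a self-coupling whose function $r\in\mathcal R_p$ attains the min-max defining $\delta(p)$. Realize it so that $Y\to\theta\to\theta'$ is a Markov chain. Then $I(Y;\theta')\le I(\theta;\theta')\le p$, so
$$\mathbb E\langle Y,\theta\rangle=\mathbb E\langle Y,\theta'\rangle+\langle u,r\rangle_\pi\le W(p)+\lambda^{1/a}\delta(p).$$
Therefore $W(\lambda p)-W(p)\le\lambda^{1/a}\delta(p)$. By (5), $w_Y(\pi)\log\lambda\le\lambda^{1/a}J_c(\pi)$. Take $\lambda=e^a$. ∎

*Proof of Theorem 1.* Put $L=eb/a$. Proposition 7 gives $w_Y(\pi)\le w_{LX}(\pi)$ for every finitely supported $\pi$.

Let $f(x)=\max_{t\in T}\{\langle x,t\rangle+\ell(t)\}$ with $T$ finite. Let $\pi$ be the law of a measurably chosen maximizer at $x=Y$. Then
$$\mathbb Ef(Y)\le w_Y(\pi)+\int\ell\,d\pi\le w_{LX}(\pi)+\int\ell\,d\pi\le\mathbb Ef(LX).$$
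Every convex $f:\mathbb R^n\to\mathbb R$ is an increasing limit of such functions, so monotone convergence finishes the proof. ∎

## 4. Proof of Theorem 3

**Lemma 8.** *Let $A$ be a finite subset of a normed space, with diameter $\Delta$. Let $\rho:A\to[0,\infty)$ and $N\ge1$. Suppose that a probability measure $\nu$ on the space gives mass at least $1/N$ to the closed ball $B(t,\rho(t))$ for each $t\in A$. Then $A$ has a partition into at most $9N$ cells such that the cell containing $t$ has diameter at most $4\rho(t)+\Delta/8$.*

*Proof.* The points with $\rho(t)\ge\Delta/4$ form one cell. For $j=1,\dots,8$, put $\rho_j=j\Delta/32$ and consider the points with $\rho_j-\Delta/32\le\rho(t)<\rho_j$. Among them choose a maximal set of centers with mutual distances greater than $2\rho_j$. The balls of radius $\rho_j$ around the centers are disjoint, so there are at most $N$ centers. Assign each point to a center within distance $2\rho_j$. The resulting cells have diameter at most $4\rho_j\le4\rho(t)+\Delta/8$. ∎

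Fix a finite nonempty $F\subset T$, and put $w=w_X(F)\le w_X(T)$. Let $\Delta_k$ denote the diameter in $\|\cdot\|_{(2^k)}$. By (3),
$$\|\cdot\|_{(\lambda p)}\le\lambda\|\cdot\|_{(p)}\quad(\lambda\ge1),\qquad\text{so}\qquad\Delta_{k+1}\le2\Delta_k.\tag{7}$$

**Step 0: the diameter.** We claim that $\Delta_0(F)\le14w$. Take $s\ne t$ in $F$, and $h\in B_1$ with $\langle h,s-t\rangle=d:=\|s-t\|_{(1)}$. The variable $\xi=\langle X,s-t\rangle$ has $\mathbb E\xi_+=\mathbb E\xi_-\le w$. Hence
$$\mathbb P(\xi\ge d/2)\le 2w/d,\qquad \mathbb P(\xi+d\ge d/2)\ge1-2w/d.$$
Since $K_X(h)\le1$, Pinsker's inequality gives $1-4w/d\le1/\sqrt2$. So $d\le14w$.

**Step 1: partitions for a fixed prior.** Let $\pi$ have support $F$. We construct increasing partitions with $\mathcal A_0=\{F\}$ such that
$$|\mathcal A_k|\le e^{6\cdot2^k},\qquad \sum_t\pi(t)\sum_{k\ge0}\Delta_k(A_k(t))\le60\,bm\,w.\tag{8}$$

For a partition $\mathcal A$ of $F$, let $\pi_A=\pi(\cdot\mid A)$ and
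$$\Psi_{\mathcal A}(S)=\sum_{A\in\mathcal A}\pi(A)\,\Psi_{\pi_A}(S|_A)\ge0.$$
Refining $\mathcal A$ does not increase $\Psi_{\mathcal A}(S)$, because a mixture of optimal couplings for the subcells of $A$ is a coupling for $A$.

Put $p_k=2^k/m$ and $\epsilon=1-2^{-1/b}\ge1/(2b)$. Start with $S_{-1}=0$. Suppose that $\mathcal A_k$ and $S_{k-1}:F\to B_{p_{k-1}}$ have been constructed.

*The next signal.* Consider families $(P_t)_{t\in F}$ and $(Q_A)_{A\in\mathcal A_k}$ of probability measures, with $P_t$ carried by $A_k(t)$ and $Q_A$ carried by $A$, such that
$$\mathrm{KL}(P_t\|Q_{A_k(t)})\le p_k\qquad\text{for all }t\in F.$$
The corresponding functions $r(t)=t-\int s\,dP_t(s)$ form a nonempty compact convex set $\mathcal R$, since KL is jointly convex and lower semicontinuous. By the minimax theorem there are $r_k\in\mathcal R$ and $u_k:F\to B_{p_k}$ with
$$\langle u_k,r\rangle_\pi\ge\sum_t\pi(t)\|r_k(t)\|_{(p_k)}\qquad\text{for all }r\in\mathcal R.$$

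Set $S_k=S_{k-1}+\epsilon u_k$. By (4), it takes values in $B_{p_k}$. Lemma 6, applied to $S_k$ on each cell, therefore produces an element of $\mathcal R$. Together with (7), this gives
$$\Psi_{\mathcal A_k}(S_{k-1})-\Psi_{\mathcal A_k}(S_k)\ge\frac1{2bm}\sum_t\pi(t)\|r_k(t)\|_{(2^k)}.\tag{9}$$

*The next partition.* Let $(P_t)$ and $(Q_A)$ be measures that define $r_k$. Fix $A\in\mathcal A_k$ and $t\in A$. Let $\bar\theta$ be the average of $m$ independent samples from $P_t$. Symmetrization with an independent sample, followed by $(\mathrm T_m)$, gives
$$\mathbb E\|\bar\theta-\mathbb E\bar\theta\|_{(2^k)}\le\Delta_k(A)/64.$$
So, with probability at least $1/2$,
$$\|\bar\theta-t\|_{(2^k)}\le\rho(t):=\|r_k(t)\|_{(2^k)}+\Delta_k(A)/32.$$

Let $\nu_A$ be the law of the average of $m$ independent samples from $Q_A$. Then $\mathrm{KL}(\mathcal L(\bar\theta)\|\nu_A)\le mp_k=2^k$. The standard inequality $P(E)\log(1/Q(E))\le\mathrm{KL}(P\|Q)+\log2$ yields
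$$\nu_A\big(B(t,\rho(t))\big)\ge\tfrac14e^{-2^{k+1}}.$$
Lemma 8 splits $A$ into at most $36e^{2^{k+1}}\le e^{6\cdot2^k}$ cells. Doing this for each $A$ defines $\mathcal A_{k+1}$, and $|\mathcal A_{k+1}|\le e^{6\cdot2^{k+1}}$. By Lemma 8 and (7),
$$\Delta_{k+1}(A_{k+1}(t))\le8\|r_k(t)\|_{(2^k)}+\tfrac12\Delta_k(A_k(t)).$$

*Summation.* Summing the last inequality over finite ranges of $k$ and passing to the limit,
$$\sum_k\Delta_k(A_k(t))\le2\Delta_0(F)+16\sum_k\|r_k(t)\|_{(2^k)}.$$
Since $\Psi_{\mathcal A_{k+1}}(S_k)\le\Psi_{\mathcal A_k}(S_k)$, the left sides of (9) sum to at most $\Psi_\pi(0)\le w$. Thus the double sum in (8) is at most $28w+32bm\,w$, which proves (8).

**Step 2: removing the prior.** In (8) we may replace $\mathcal A_k$ by the partition into singletons for all $k\ge|F|$. Only finitely many sequences then remain. By continuity, for every probability measure $\pi$ on $F$ one of them satisfies (8).

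Von Neumann's minimax theorem now gives a *random* sequence $(\mathcal A_k)$ with $|\mathcal A_k|\le e^{6\cdot2^k}$ for which the numbers $\rho_k(t)=2\,\mathbb E\Delta_k(A_k(t))$ satisfy
$$\sum_k\rho_k(t)\le120\,bm\,w\qquad\text{for every }t\in F.$$

Draw this sequence, then a uniform cell of $\mathcal A_k$, then a uniform point of that cell. Let $\nu_k$ be the law of this point. By Markov's inequality, $\nu_k(B(t,\rho_k(t)))\ge\frac12e^{-6\cdot2^k}$, where the ball is taken in $\|\cdot\|_{(2^k)}$.

Start from $\mathcal A'_0=\{F\}$. Obtain $\mathcal A'_{k+1}$ by applying Lemma 8, with $\nu_k$ and $\rho_k$, to each cell of $\mathcal A'_k$. Each cell splits into at most $18e^{6\cdot2^k}\le e^{9\cdot2^k}$ pieces, so $|\mathcal A'_k|\le e^{9\cdot2^k}\le2^{2^{k+4}}$. As in Step 1,
$$\sum_k\Delta_k(A'_k(t))\le2\Delta_0(F)+16\sum_k\rho_k(t).$$
Prepending four trivial partitions makes the sequence admissible. By (7),
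$$\gamma_c(F)\le15\Delta_0(F)+16\max_t\sum_k\Delta_k(A'_k(t))\le C\,bm\,w_X(T).$$

**Step 3: infinite $T$.** For each finite $F\subset T$, number the cells of the admissible sequence just constructed. This gives maps $\ell_k^F:T\to\{1,\dots,2^{2^k}\}$, set equal to $1$ off $F$. By Tychonoff's theorem this net has a cluster point $(\ell_k)$.

On any finite set of points and levels, $(\ell_k)$ agrees with $(\ell_k^F)$ for some $F$ containing those points. Hence the level sets of the maps $\ell_k$ form an admissible sequence for $T$. For the same reason, every finite sum $\sum_k\|s_k-s_k'\|_{(2^k)}$ with $s_k,s_k'\in A_k(t)$ is at most $Cbm\,w_X(T)$. This proves Theorem 3. ∎

## 5. Gibbs measures

### 5.1 The type condition

For every even cost and every $p>0$,
$$\|t\|_{(p)}\le p+c^*(t),\qquad\text{and}\qquad\|t\|_{(p)}\le p\ \Longrightarrow\ c^*(t)\le p.\tag{10}$$
The first statement is Young's inequality. For the second, if $c(h)\le p$ then $\langle t,h\rangle\le p$. If $c(h)>p$, then $ph/c(h)\in B_p$, so $\langle t,h\rangle\le c(h)$.

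**Lemma 9.** *Let $c(h)=\sum_jc_j(\langle v_j,h\rangle)$, where the $v_j$ span $\mathbb R^n$ and the $c_j$ are even and convex. Suppose that each $f\in\{c_j,c_j^*\}$ is finite, vanishes exactly at $0$, and satisfies $f(2x)\le Df(x)$. Then $c$ is an even $(1,D-1)$-cost, and it satisfies $(\mathrm T_m)$ with $m$ depending only on $D$.*

*Proof.* Only $(\mathrm T_m)$ needs proof. Let $b=\max(D-1,2)$ and $\tau=b/(b-1)\in(1,2]$. Fix $j$ and put $\psi=c_j^*$. Then
$$s^\tau\psi(x)\le\psi(sx)\le s^b\psi(x)\qquad(s\ge1).$$
The upper bound comes from the doubling of $\psi$. The lower bound is the Legendre dual of $c_j(sh)\le s^bc_j(h)$.

Take reals $x_1,\dots,x_m$, not all zero, and put $M=(\frac1m\sum|x_i|^\tau)^{1/\tau}$. Averaging the inequality $\psi(x_i)\ge\psi(M/2)\big((2|x_i|/M)^\tau-1\big)$ gives $\psi(M/2)\le\frac1m\sum\psi(x_i)$.

The Rademacher sum $\xi=\sum\varepsilon_ix_i/(m^{1/\tau}M)$ has variance at most $1$, since $\tau\le2$. Khintchine's inequality gives $1+\mathbb E|\xi|^b\le C_b$. Therefore
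$$\mathbb E\,\psi\Big(\frac{\sum_i\varepsilon_ix_i}{2m^{1/\tau}}\Big)=\mathbb E\,\psi(\xi M/2)\le C_b\,\psi(M/2)\le\frac{C_b}m\sum_i\psi(x_i).\tag{11}$$

By Fenchel duality,
$$c^*(t)=\min\Big\{\sum_jc_j^*(s_j):\ t=\sum_js_jv_j\Big\}.\tag{12}$$
By homogeneity we may assume that $\max_i\|t_i\|_{(p)}=p$, so $c^*(t_i)\le p$ by (10). Take an optimal representation (12) of each $t_i$, apply (11) for each $j$, and sum over $j$. This gives $\mathbb E\,c^*\big(\sum_i\varepsilon_it_i/(2m^{1/\tau})\big)\le C_bp$. By (10),
$$\mathbb E\Big\|\sum_i\varepsilon_it_i\Big\|_{(p)}\le2m^{1/\tau}(1+C_b)\,p.$$
Since $\tau>1$, this is at most $mp/64$ once $m$ is large in terms of $D$. ∎

### 5.2 Matching bounds for $K_X$ and $\Lambda_X$

In this subsection, all implicit constants depend only on $\Phi$.

**Proposition 10.** *For $X$ as in Theorem 4, there are a cost $c$ as in Lemma 9 and a constant $L$, with $D,L\lesssim1$, such that*
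$$K_X\le c\qquad\text{and}\qquad\Lambda_{X/L}\le c^*.$$

*Proof.* **(a) Bregman divergences.** For $\phi\in\Phi$, put
$$D_\phi(z,h)=\phi(z+h)-\phi(z)-\phi'(z)h=h^2\int_0^1(1-\tau)\,\phi''(z+\tau h)\,d\tau.$$
For $x>0$ we have $\phi'(x)\asymp x\phi''(x)$. Also, $\phi''$ changes by a bounded factor when its argument does. We claim that, for $h\neq0$,
$$D_\phi(z,h)\asymp h^2\,\phi''(|z|+|h|).\tag{13}$$

Put $R=|z|+|h|$. If $|h|\le|z|/2$, then $|z+\tau h|\in[R/3,R]$ for all $\tau\in[0,1]$, and (13) follows. Otherwise $|h|\ge R/3$. The integral is then at most $2\phi'(R)/|h|\lesssim\phi''(R)$. Moreover $|z+\tau h|\in[R/24,R]$ on a subset of $[0,\frac12]$ of measure at least $\frac14$, which gives the lower bound.

This argument used only $\alpha,\beta>-1$. Since $(\phi^*)''(\phi'(x))=1/\phi''(x)$, the function $\phi^*$ has the same form as $\phi$, with exponents $-\alpha/(1+\alpha)$ and $-\beta/(1+\beta)$. Both exceed $-1$, so (13) also holds for $\phi^*$.

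For $s\ne0$, write $|s|=\phi'(y)$ with $y>0$. Using $\phi'(|z|)+\phi'(y)\asymp\phi'(|z|+y)$, we obtain
$$D_\phi^*(z,s):=\sup_h\{sh-D_\phi(z,h)\}=D_{\phi^*}(\phi'(z),s)\asymp\frac{s^2}{\phi''(|z|+y)}.\tag{14}$$

**(b) Marginals.** Let $\xi_j=\langle v_j,X\rangle$ and $\sigma_j^2=\mathbb E\xi_j^2$. By Prékopa's theorem, the density of $\xi_j$ is $e^{-\phi_j}$ times an even log-concave function. That function is nonincreasing in $|x|$. Hence $\sigma_j^2$ is at most the variance of the density proportional to $e^{-\phi_j}$, so $\sigma_j\lesssim1$.

We use two standard facts about a centered log-concave variable with standard deviation $\sigma$. Its density is at most $1/\sigma$, and its $k$-th absolute moment is at most $C_k\sigma^k$. Dropping the index $j$, we claim that for both signs
$$\mathbb E\big[\phi''(|\xi|+y)^{\pm1}\big]\lesssim\phi''(\sigma+y)^{\pm1}\qquad(y>0).\tag{15}$$
Consider the ratio $\big(\phi''(|\xi|+y)/\phi''(\sigma+y)\big)^{\pm1}$.

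- If $|\xi|\ge\sigma$, it is $\lesssim(|\xi|/\sigma)^{\max(|\alpha|,|\beta|)}$.
- If $|\xi|<\sigma\le y$, it is $\lesssim1$.
- If $|\xi|<\sigma$ and $y<\sigma$, both arguments lie in $(0,2\sigma]$, where $\phi''(x)\asymp x^\alpha$. The ratio is then $\lesssim(\sigma/|\xi|)^{|\alpha|}$.

Each case contributes a bounded expectation. In the last case this uses the density bound and $|\alpha|<1$. This proves (15).

**(c) The cost.** Define $d_j(h)=D_{\phi_j}(\sigma_j,|h|)$. This function is even and convex, and $d_j^*(s)=D^*_{\phi_j}(\sigma_j,|s|)$. By (13) for $\phi_j$ and $\phi_j^*$, both $d_j$ and $d_j^*$ are finite, vanish exactly at $0$, and are doubling with constant $\lesssim1$. By (13)–(15) there is $L\lesssim1$ such that
$$\mathbb ED_{\phi_j}(\xi_j,h)\le L\,d_j(h),\qquad\mathbb ED^*_{\phi_j}(\xi_j,s)\le L\,d_j^*(s).\tag{16}$$

Set $c_j=Ld_j$ and $c(h)=\sum_jc_j(\langle v_j,h\rangle)$. Let $V(x)=\sum_j\phi_j(\langle v_j,x\rangle)$. By symmetry $\mathbb E\phi_j'(\xi_j)=0$, so
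$$K_X(h)=\mathbb E[V(X+h)-V(X)]=\sum_j\mathbb ED_{\phi_j}(\xi_j,\langle v_j,h\rangle)\le c(h).$$

**(d) The Laplace transform.** Let $t=\sum_js_jv_j$, and put $H(z)=\sum_jD^*_{\phi_j}(\langle v_j,z\rangle,s_j)$. For $z=(1-\tau)x+\tau y$ with $0<\tau<1$, convexity of $V$ gives
$$\begin{aligned}(1-\tau)V(x)+\tau V(y)&\ge V(z)+\tau\big[V(y)-V(z)-\langle\nabla V(z),y-z\rangle\big]\\&\ge V(z)+\tau\big[\langle t,y-z\rangle-H(z)\big].\end{aligned}$$
Apply the Prékopa–Leindler inequality to the functions $e^{-V(x)}$, $e^{\langle t,y\rangle-V(y)}$ and $e^{\tau(\langle t,z\rangle+H(z))-V(z)}$. It yields
$$e^{\tau\Lambda_X(t)}\le\mathbb E\,e^{\tau(\langle t,X\rangle+H(X))}.$$

By (14) and $\beta>-1$, the function $H$ grows at most linearly, while $V$ is superlinear. So we may take logarithms, divide by $\tau$, and let $\tau\to0$. With (16), this gives
$$\Lambda_X(t)\le\mathbb EH(X)\le L\sum_jd_j^*(s_j)=\sum_jc_j^*(Ls_j).$$
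Minimizing over the representations of $t$ and using (12), we get $\Lambda_X(t)\le c^*(Lt)$. ∎

### 5.3 Proofs of Theorem 4 and Corollary 5

*Proof of Theorem 4.* Take $c$ and $L$ from Proposition 10. Statement 3 is Theorem 1 applied to $Y/L$. Lemma 9 and Theorem 3 give $\gamma_c(T)\lesssim w_X(T)$.

Let $p\ge1$ and $\|t\|_{(p)}=p$. By (10), $\mathbb Ee^{\pm\langle t,X\rangle/L}\le e^p$. Since $|x|^p\le(p/e)^pe^{|x|}$, we get $\|\langle t,X\rangle\|_{L^p}\le2Lp$. By homogeneity,
$$\|\langle t,X\rangle\|_{L^p}\le2L\,\|t\|_{(p)}\qquad\text{for all }t.\tag{17}$$
Hence $\gamma_X(T)\le2L\gamma_c(T)\lesssim w_X(T)$. Together with the general bound $w_X\le C\gamma_X$, this proves statement 1.

For statement 2, choose $k$ with $2^k\le p<2^{k+1}$. Every admissible sequence has $|\mathcal A_k|\le2^p<|T|$, so some cell of $\mathcal A_k$ contains two points. By (7) and (17), $\gamma_c(T)\ge\delta/(4L)$. ∎

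*Proof of Corollary 5.* Let $X$ have density proportional to $\exp(-\sum_i|x_i|^q)$ on the subspace. Theorem 4 applies to $X$. The level sets of this density are dilates of the unit ball, so $X$ has the law of $RU$ with $R>0$ independent of $U$. Consequently
$$w_X(T)=\mathbb ER\cdot w_U(T),\qquad\|\langle X,t\rangle\|_{L^p}\ge\mathbb ER\cdot\|\langle U,t\rangle\|_{L^p}.$$
Both lower bounds therefore pass from $X$ to $U$. The upper bound $w_U\le C\gamma_U$ holds in general. ∎

## 6. On the hypotheses

Doubling cannot be dropped from Theorem 3, even when all the norms are Euclidean. The following is a variant of an example in [HWW]. Let $X$ have independent coordinates with density proportional to $e^{-\cosh x}$, and put $\kappa=\mathbb E\cosh X_1$. Then
$$K_X(h)=\kappa\sum_i(\cosh h_i-1)\le c(h):=\kappa(\cosh|h|-1),\qquad\|t\|_{(p)}\asymp\log(1+p)\,|t|\quad(p\ge1).$$
Take $T=\{e_1,\dots,e_n\}$. In any admissible sequence, some point lies in a non-singleton cell at every level $k$ with $2^{2^k}<n$. So $\gamma_c(T)\gtrsim(\log\log n)^2$. On the other hand, $w_X(T)\lesssim\log\log n$ for large $n$, because $\mathbb E\exp(\frac12\cosh X_1)<\infty$.

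I do not know whether doubling is needed in Theorem 1, or whether $(\mathrm T_m)$ is needed in Theorem 3. By Corollary 2(i) and [Zh], the best dimension-free constant in the subgaussian comparison theorem lies in $[\sqrt{\pi/2},\,e]$.
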